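\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\stex}{\mathcal{X}}
\newcommand{\EE}{\mathcal{E}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Stretching and rotation with respect to a measure]{Stretching and rotation of quasiconformal mappings with respect to an arbitrary measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a line, the stretching and rotation of a quasiconformal mapping are almost everywhere quadratic in the dilatation. We find all measures with this property. They are the measures which, at almost every point and at a set of scales of full density, are nearly invariant under translations in some direction. For them the sharp planar bound of Astala, Iwaniec, Prause and Saksman holds with $k^2$ in place of $k$. Every other measure is stretched and rotated at a rate linear in $k$, and the rotation can be produced by a bilipschitz mapping. This answers a question of Hirviniemi, Prause and Saksman. For stretching, the same dichotomy holds in all dimensions.
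\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

A $K$-quasiconformal mapping $f:\C\to\C$ can shrink a short segment to a power of its length, and it can wind the segment into a logarithmic spiral. At a point $x$ both effects are recorded by the set $\stex_f(x)$ of \emph{complex stretching exponents}, that is, of limit points of
\[
\frac{\log(f(x+t)-f(x))}{\log t}\qquad\text{as } t\to0+.
\]
Put $k=(K-1)/(K+1)$. Extending \cite{Astala}, Astala, Iwaniec, Prause and Saksman \cite{AIPS} proved that, outside a set of zero $s$-dimensional Hausdorff measure, every $\tau\in\stex_f(x)$ satisfies
\begin{equation}\label{eq:aips}
|\tau-1|\le k\,|\tau+1-s|.
\end{equation}
This is sharp for each $0\le s\le2$, so in general $\tau-1$ is of order $k$.

A line does better. Hirviniemi, Prause and Saksman \cite{HPS} showed that
\begin{equation}\label{eq:hps}
\stex_f(x)\subset\overline B\Big(\frac1{1-k^4},\frac{k^2}{1-k^4}\Big)
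\end{equation}
for almost every $x\in\R$, which is \eqref{eq:aips} for $s=1$ with $k^2$ in place of $k$. Quadratic bounds for the distortion of dimension on a line appear in \cite{BP,Smi,PrSm}; see also \cite{NiPr} and the survey \cite{Tyson}. At the end of \cite{HPS} the authors ask what structure a set must have to take the place of the line, and they suggest curves of given dimension or smoothness.

We answer this for every Radon measure $\nu$ on $\R^n$, $n\ge2$. If $U$ is a ball or a cube of diameter $d$, let
\begin{equation}\label{eq:a}
a(U)=\min_{|e|=1}\ \sup_\psi\ \frac{d}{\nu(U)}\Big|\int\partial_e\psi\,d\nu\Big|,
\end{equation}
where $\psi$ runs over smooth functions with compact support in the interior of $U$ and $\|D^2\psi\|_\infty\le d^{-2}$. We put $a(U)=0$ if $\nu(U)=0$. Then $0\le a(U)\le1$, and $a(U)$ vanishes exactly when $\nu$ is, inside $U$, a superposition of length measures on parallel lines. A point $x$ in the support of $\nu$ is called \emph{fibred} if
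\[
\lim_{m\to\infty}\frac1m\sum_{j=1}^m a\big(B(x,2^{-j})\big)=0 .
\]
The direction $e$ may change with the scale, and no rate of convergence is required. Let $F_\nu$ be the set of fibred points, and let
\[
s(x)=\liminf_{r\to0}\frac{\log\nu(B(x,r))}{\log r}
\]
be the lower local dimension. Our main result is the following dichotomy.

\begin{theorem}\label{th:main}
Let $\nu$ be a Radon measure on $\C$.

\textup{(i)} If $\phi:\C\to\C$ is $K$-quasiconformal and $k=(K-1)/(K+1)$, then for $\nu$-almost every $x\in F_\nu$ we have $1\le s(x)\le2$ and
\begin{equation}\label{eq:main}
|\tau-1|\le k^2\,|\tau+1-s(x)|\qquad\text{for all }\tau\in\stex_\phi(x).
\end{equation}
In particular, $\stex_\phi(x)$ lies in the disk \eqref{eq:hps}. If $\phi$ is also bilipschitz, then $\stex_\phi(x)=\{1\}$ for $\nu$-almost every $x\in F_\nu$.

\textup{(ii)} There is a Borel function $\beta\ge0$, positive $\nu$-almost everywhere outside $F_\nu$, with the following property. For each $\lambda\in\D$ there is a quasiconformal $f_\lambda:\C\to\C$ with $k\le|\lambda|$ such that
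\[
1+\lambda\beta(x)\in\stex_{f_\lambda}(x)\qquad\text{for every }x\in\C .
\]
For purely imaginary $\lambda$, the mapping $f_\lambda$ is $(1+|\lambda|)$-bilipschitz.
\end{theorem}

\noindent No doubling, porosity or self-similarity is assumed. It follows that any improvement of the linear order implies the full estimate \eqref{eq:hps}, and that bilipschitz mappings already decide which case occurs.

\begin{corollary}\label{co:equiv}
For a Radon measure $\nu$ on $\C$ the following are equivalent.
\begin{enumerate}
\item[(a)] Almost every point is fibred.
\item[(b)] Every quasiconformal mapping satisfies \eqref{eq:hps} almost everywhere.
\item[(c)] There is a function $\varepsilon(k)=o(k)$, $k\to0$, such that every quasiconformal $f$ satisfies $\stex_f(x)\subset\overline B(1,\varepsilon(k))$ almost everywhere.
\item[(d)] Every orientation preserving bilipschitz homeomorphism of $\C$ has zero rate of rotation almost everywhere.
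\end{enumerate}
\end{corollary}

The part about stretching does not depend on the dimension. For a homeomorphism $f$ of $\R^n$, the \emph{stretching exponents} at $x$ are the limit points of $\log|f(y)-f(x)|/\log|y-x|$ as $y\to x$.

\begin{theorem}\label{th:space}
Let $\nu$ be a Radon measure on $\R^n$, $n\ge3$.

\textup{(i)} If $f:\R^n\to\R^n$ is $K$-quasiconformal, then at $\nu$-almost every $x\in F_\nu$ all its stretching exponents $\alpha$ satisfy $|\alpha-1|\le C(n)(K-1)^2$.

\textup{(ii)} There is a Borel function $\beta\ge0$, positive $\nu$-almost everywhere outside $F_\nu$, such that for each $\lambda\in(-1,1)$ some $(1+|\lambda|)$-quasiconformal mapping of $\R^n$ has the stretching exponent $1+\lambda\beta(x)$ at every $x$.
\end{theorem}

For the upper bounds we work with martingales on segments, in the spirit of \cite{Mak}, and pass from segments to $\nu$ by averaging over scales as in \cite{HoSh}. In the plane we then apply the Schwarz lemma along a holomorphic motion, as in \cite{Astala,AIPS,HPS}. Dimension estimates for quasicircles are not needed.

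The converse is the main part of the work. The examples in \cite{AIPS,Bon} construct the set together with the mapping, whereas here the measure is given. We first find a function which grows along $\nu$-typical sequences of scales but has bounded mean oscillation on all chord-arc curves. This step uses the duality between families of curves and sets that are small on curves, which comes from the theory of Lipschitz differentiability \cite{ACP,AlMa}. We then realize small multiples of this function, up to a bounded error, as logarithms of derivatives. The closest results in spirit that we know concern conformal dimension: by Keith and Laakso \cite{KeLa}, a family of curves in a weak tangent is the obstruction to lowering the dimension of an Ahlfors regular space, and by \cite{DaEB} such families force Euclidean tangents to split off a line. The deformations in \cite{KeLa} are changes of metric, not mappings of $\R^n$.

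\section{Prerequisites}\label{se:prereq}

We refer to \cite{AIM,Vai} for quasiconformal mappings. A $K$-quasiconformal mapping of $\R^n$ is quasisymmetric, with bounds depending only on $K$ and $n$, and its stretching exponents lie in $[1/K,K]$. Conversely, suppose that an orientation preserving continuous injection $f:\R^n\to\R^n$ satisfies
\[
\max_{|y-x|=r}|f(y)-f(x)|\le H\min_{|y-x|=r}|f(y)-f(x)|
\]
for all $x$ and $r$. Then $f$ is onto and $H^{n-1}$-quasiconformal. For $n\ge3$ we also use Reshetnyak's stability theorem \cite{Resh}: there are $K_0>1$ and $C$, depending only on $n$, such that if $f:\R^n\to\R^n$ is $K$-quasiconformal with $K\le K_0$, then for every ball $B(x,r)$ some M\"obius transformation $M$ satisfies
\begin{equation}\label{eq:resh}
|M^{-1}(f(y))-y|\le C(K-1)r,\qquad y\in B(x,r).
\end{equation}

In the definition of $\stex_f(x)$ any branch of the logarithm that is continuous in $t$ may be used. For $\tau\in\stex_f(x)$, the number $\Re\tau$ is a stretching exponent and $\Im\tau/\Re\tau$ is a \emph{rate of rotation}.

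Fix $\nu$. From now on, `almost every' refers to $\nu$. By the differentiation theorem \cite[Chapter 2]{Mat}, every Radon measure $\sigma$ satisfies
\begin{equation}\label{eq:diff}
\sigma(B(x,r))=O\big(\nu(B(x,r))\big),\qquad r\to0,
\end{equation}
at almost every $x$. Taking $\sigma$ to be Lebesgue measure gives $s(x)\le n$.

We use a translate of the grid of half-open dyadic cubes. The side of a cube $Q$ is $\ell(Q)$, and $Q_j(x)$ is the cube of side $2^{-j}$ containing $x$. By Borel's theorem on normal numbers and Fubini's theorem, we can choose the translation so that almost every $x$ is \emph{normal}. This means that for each $T\ge1$ the cube $Q_{j+T}(x)$ takes each of its $2^{nT}$ possible positions in $Q_j(x)$ with frequency $2^{-nT}$, both along all $j$ and along multiples of $T$.

The law of large numbers for martingale differences will be used in the following form. Suppose that the functions $X_m$ are uniformly bounded and that $X_m$ is constant on cubes of side $2^{-(m+1)T}$. Let $\overline X_m(x)$ be its $\nu$-average over $Q_{mT}(x)$. Then
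\begin{equation}\label{eq:lln}
\frac1M\sum_{m<M}\big(X_m-\overline X_m\big)\to0\qquad\text{almost everywhere.}
\end{equation}

A function $b:\R^n\times(0,\infty)\to\C$, continuous in the first variable, is \emph{slowly varying} with constant $C$ if
\[
|b(x,r)-b(x',r')|\le C\qquad\text{whenever }|x-x'|\le r\text{ and }r/2\le r'\le r .
\]
A \emph{graph} will mean the graph of a $4\sqrt n$-Lipschitz function from one of the coordinate axes to its orthogonal complement. There is $C_0=C_0(n)$ such that a graph has length at most $C_0\ell(Q)$ in any cube $Q$, and meets at most $C_02^j$ of the cubes $j$ generations below $Q$. An arc is \emph{chord-arc} if the length of each subarc is at most twice the distance between its endpoints.

\section{Proofs of Theorems \ref{th:main} and \ref{th:space}}\label{se:proofs}

We start with two elementary facts about fibred points.

\begin{lemma}\label{lem:basic}
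Almost every $x$ is fibred if and only if $m^{-1}\sum_{j<m}a(Q_j(x))\to0$. At every fibred point, $s(x)\ge1$.
\end{lemma}

\begin{proof}
If $U\subset U'$, then by the definition
\begin{equation}\label{eq:mono}
a(U)\,\nu(U)\le\frac{\diam U'}{\diam U}\,a(U')\,\nu(U').
\end{equation}
Let $x$ be normal and satisfy \eqref{eq:diff} for Lebesgue measure, and let $2^p>\sqrt n$. Except for a set of $j$ of density at most $2n2^{-p}$, we have
\[
B(x,2^{-j-p})\subset Q_j(x)\subset B(x,2^{p-j}).
\]
The logarithms of the ratios $\nu(B(x,2^{p-j}))/\nu(B(x,2^{-j-p}))$ are non-negative, and by telescoping their sum over $j\le m$ is at most $2pnm+O(1)$. So these ratios exceed $\Lambda$ only on a set of upper density at most $2pn/\log\Lambda$. Now apply \eqref{eq:mono}, and let first $\Lambda$ and then $p$ tend to infinity. We see that $a(Q_j(x))$ tends to zero along a set of density one exactly when $a(B(x,2^{-j}))$ does. This is the first claim.

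For the second, fix $T\ge5$. Take a smooth $0\le\psi\le1$ which equals $1$ on $B(x,2^{-T}r)$ and is supported in $B(x,2^{1-T}r)$. In the optimal direction for $B=B(x,r)$ it has $2^{T-3}$ translates with disjoint supports in $B$. Their integrals differ from $\int\psi\,d\nu$ by at most $C_T\,a(B)\nu(B)$. Hence
\[
\nu(B(x,2^{-T}r))\le\big(2^{3-T}+C_T\,a(B)\big)\,\nu(B).
\]
At a fibred point the factor is at most $2^{4-T}$ for $r=2^{-mT}$ and a set of $m$ of density one. Thus $s(x)\ge1-4/T$ for every $T$.
\end{proof}

The next proposition carries estimates on segments over to $F_\nu$. All our upper bounds come from it.

\begin{proposition}\label{pr:average}
Let $b$ be slowly varying, and suppose that for some $\kappa\ge0$ and $C$,
\begin{equation}\label{eq:segment}
\Big|\frac1h\int_0^hb(x+te,\rho)\,dt-b(x,h)\Big|\le\kappa\log\frac h\rho+C
\end{equation}
for all $x$, all $|e|=1$ and all $0<\rho\le h$. Then for almost every $x\in F_\nu$,
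\[
\limsup_{r\to0}\frac{|b(x,r)|}{\log(1/r)}\le\kappa .
\]
\end{proposition}

\begin{proof}
Mollifying $b(\cdot,r)$ at scale $r$ changes it by a bounded amount, so we may assume that $|D_x^ib(x,r)|\le Cr^{-i}$ for $i=1,2$. Fix $\delta=2^{-p}\le1/4$ and an integer $T\ge2p$. Put $b_Q=b(x_Q,\ell(Q))$, where $x_Q$ is the centre of $Q$, and
\[
X_m(x)=b_{Q_{(m+1)T}(x)}-b_{Q_{mT}(x)} .
\]
Then $|X_m|\le CT$. Let $Y_m$ be the indicator function of the union, over the cubes $Q$ of side $2^{-mT}$, of the subcubes of side $\delta\ell(Q)$ that touch $\partial Q$.

Let $Q$ have side $\ell=2^{-mT}$ and positive measure, and put $\rho=2^{-T}\ell$. Choose a smooth $0\le\chi\le1$ which equals $1$ on $Q\cap\{Y_m=0\}$ and vanishes within distance $\delta\ell/2$ of the complement of $Q$, with $|D^i\chi|\le C(\delta\ell)^{-i}$ for $i=1,2$. For $g=\chi\cdot(b(\cdot,\rho)-b_Q)$ we have on $Q$
\[
\Big|\overline X_m-\frac1{\nu(Q)}\int g\,d\nu\Big|\le C+CT\,\overline Y_m .
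\]
Let $e$ be the optimal direction for $Q$, let $h=\delta^2\ell$, and put
\[
\tilde g(y)=\frac1h\int_0^hg(y+te)\,dt .
\]
All these translates of $g$ are supported in the interior of $Q$. Integrating their derivatives in the direction $e$, we get from \eqref{eq:a}
\[
\Big|\int(g-\tilde g)\,d\nu\Big|\le C_{\delta,T}\,a(Q)\,\nu(Q).
\]
On a segment of length $h$ the function $\chi$ varies by at most $C\delta$. Also $|b(y,h)-b_Q|\le C\log(1/\delta)$ on $Q$. Hence \eqref{eq:segment} gives
\[
|\tilde g|\le\kappa T\log2+C\log(1/\delta)+C\delta T .
\]
Altogether,
\[
|\overline X_m(x)|\le\kappa T\log2+C\log(1/\delta)+C\delta T+CT\,\overline Y_m(x)+C_{\delta,T}\,a(Q_{mT}(x)).
\]
Average this over $m$. At almost every fibred point the last term has mean zero, by Lemma \ref{lem:basic}. By normality and \eqref{eq:lln}, the mean of $\overline Y_m$ is at most $2n\delta$. Applying \eqref{eq:lln} to $X_m$, whose sums telescope, we obtain
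\[
\limsup_{r\to0}\frac{|b(x,r)|}{\log(1/r)}\le\kappa+C\delta+\frac{C\log(1/\delta)}T .
\]
Let $T\to\infty$ and then $\delta\to0$.
\end{proof}

We turn to the converse. The key lemma says that the part of $\nu$ which often fails to be invariant can be caught by a function that is small on every graph.

\begin{lemma}\label{lem:thin}
For all $\theta,\eta\in(0,1)$ there is $T=T(\theta,\eta,n)$ with the following property. Given a dyadic cube $Q$, let $\EE(Q)$ consist of those cubes $Q'$, $T$ generations below $Q$, for which at least $\theta T$ of the cubes $P$ with $Q'\subsetneq P\subset Q$ have $a(P)>\theta$. Then there are numbers $w(Q')\in[0,1]$, $Q'\in\EE(Q)$, such that
\begin{gather}
\sum_{Q'\cap\Gamma\ne\emptyset}w(Q')\le\eta2^T\quad\text{for every graph }\Gamma,\label{eq:thin}\\
\sum_{Q'\in\EE(Q)}(1-w(Q'))\,\nu(Q')\le\theta\,\nu(Q).\label{eq:catch}
\end{gather}
\end{lemma}

\begin{proof}
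We may assume that $\ell(Q)=\nu(Q)=1$. Write $\EE=\EE(Q)$. The conditions \eqref{eq:thin} amount to finitely many linear inequalities. By linear programming duality, the maximum of $\sum_{\EE}w(Q')\nu(Q')$ under these conditions equals
\[
\eta2^T\sum_\Gamma p_\Gamma+\sum_{Q'\in\EE}\big(\nu(Q')-p(Q')\big)_+,\qquad p(Q')=\sum_{\Gamma\cap Q'\ne\emptyset}p_\Gamma ,
\]
for some finite family of graphs and weights $p_\Gamma\ge0$. Suppose that the maximizer violates \eqref{eq:catch}. Then
\[
\theta+\eta2^T\sum_\Gamma p_\Gamma\le\sum_{Q'\in\EE}\min\big(\nu(Q'),p(Q')\big)\le1 .
\]
We show that this bounds $T$.

Keep only the graphs over one axis, say the first, chosen so that the middle sum is still at least $\theta/n$. Write such a graph as $x_1\mapsto\gamma(x_1)=(x_1,h(x_1))$, and put
\[
V_\Gamma(x)=2^{nT}\gamma'(x_1)\quad\text{if }|x-\gamma(x_1)|\le C2^{-T},\qquad V_\Gamma(x)=0\quad\text{otherwise}.
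\]
Here $C=C(n)$ is so large that this tube contains every $Q'$ meeting $\Gamma$. The field $V_\Gamma$ is divergence free, since it is a superposition of translates of the oriented curve $\Gamma$. Let $V=\sum p_\Gamma V_\Gamma$, and let $\mu$ be the measure whose density is the first component $V_1$. Then
\[
|V|\le CV_1,\qquad\mu(Q)\le C/\eta,\qquad\sum_{Q'\in\EE}\min\big(\nu(Q'),\mu(Q')\big)\ge\theta/n .
\]

Put $\sigma=\nu+\mu$, and fix $\varkappa=c(n)\theta\eta$ so that $\varkappa\,\sigma(Q)\le\theta/2n$. Call a cube $P\subset Q$ \emph{balanced} if both $\nu(P)$ and $\mu(P)$ exceed $\varkappa\,\sigma(P)$. The cubes $Q'$ inside the maximal unbalanced cubes contribute at most $\varkappa\,\sigma(Q)$ to the last sum. So the cubes of $\EE$ all of whose ancestors in $Q$ are balanced have total $\sigma$-measure at least $\theta/2n$. By the definition of $\EE$,
\begin{equation}\label{eq:many}
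\sum_{P\text{ balanced},\ a(P)>\theta}\sigma(P)\ge\frac{\theta^2T}{2n}.
\end{equation}

On the other hand, the vectors
\[
M(P)=\frac1{\sigma(P)}\Big(\nu(P),\int_PV\,dx\Big)\in\R^{1+n}
\]
form a martingale with respect to $\sigma$, bounded by $C(n)$. Let $P$ be balanced and put $\xi=\nu(P)^{-1}\int_PV\,dx$, so that $\varkappa\le|\xi|\le C/\varkappa$. The linear map $(u,v)\mapsto v-u\xi$ annihilates $M(P)$. Hence for each subcube $P'$ of positive $\sigma$-measure,
\[
\Big|\int_{P'}V\,dx-\xi\,\nu(P')\Big|\le\frac C\varkappa\,|M(P')-M(P)|\,\sigma(P').
\]
Let $\psi$ be a test function for $a(P)$. Since $V$ is divergence free,
\[
\int\xi\cdot\nabla\psi\,d\nu=\int\nabla\psi\cdot(\xi\,d\nu-V\,dx).
\]
Replace $\nabla\psi$ by a constant on each cube $P'$ that lies $q$ generations below $P$. With $e=\xi/|\xi|$ this gives
\[
a(P)\le\frac C{\varkappa^3}\Big(2^{-q}+\frac1{\sigma(P)}\sum_{P'}|M(P')-M(P)|\,\sigma(P')\Big).
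\]
Fix $q$ with $C\varkappa^{-3}2^{-q}\le\theta/2$. By the Cauchy--Schwarz inequality, every cube $P$ in \eqref{eq:many} satisfies
\[
\sum_{P'}|M(P')-M(P)|^2\,\sigma(P')\ge c\,\theta^2\varkappa^6\sigma(P).
\]
By the orthogonality of martingale differences, the left sides add up to at most $Cq\,\sigma(Q)\le Cq/\eta$. So the sum in \eqref{eq:many} is bounded independently of $T$, which is a contradiction when $T$ is large.
\end{proof}

We now assemble these functions over all scales.

\begin{proposition}\label{pr:potential}
There is a function $N\ge0$, slowly varying with constant $1$ and with $N(\cdot,1)\le1$, such that
\[
\limsup_{r\to0}\frac{N(x,r)}{\log(1/r)}>0\qquad\text{for almost every }x\notin F_\nu ,
\]
and such that for every chord-arc curve $\gamma$ of length $\ell$ starting at $x_0$,
\begin{equation}\label{eq:bmo}
\int_\gamma e^{|N(x,\rho)-N(x_0,\ell)|}\,ds(x)\le2\ell,\qquad0<\rho\le\ell .
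\end{equation}
\end{proposition}

\begin{proof}
Fix $\theta\in(0,1)$. Choose $\eta$ so that $\zeta:=2^{-\theta}(1+C_0\eta)<1$, and take $T$ from Lemma \ref{lem:thin}. For now, constants may depend on $\theta$. We use only the cubes of side $2^{-mT}$, $m\ge0$, and call $m$ their \emph{level}. Apply the lemma in each of them, and put $w(Q')=0$ for the remaining cubes of the next level. Define $W=0$ at level $0$, and
\[
W(Q')=W(Q)+w(Q')-\theta
\]
when $Q'\subset Q$ is one level below $Q$.

First we show that $W$ grows at points which are not fibred. Suppose that
\begin{equation}\label{eq:5theta}
\limsup_{m\to\infty}\frac1m\sum_{j<m}a(Q_j(x))>5\theta .
\end{equation}
If $Q_{(m+1)T}(x)\notin\EE(Q_{mT}(x))$, then the mean of $a(Q_j(x))$ over $mT\le j<(m+1)T$ is at most $2\theta$. So the other values of $m$ have upper density at least $3\theta$. By \eqref{eq:catch} and \eqref{eq:lln}, almost every point with \eqref{eq:5theta} satisfies
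\begin{equation}\label{eq:growth}
\limsup_{m\to\infty}\frac{W(Q_{mT}(x))}m\ge3\theta-\theta-\theta=\theta .
\end{equation}

Along a graph $\Gamma$, by contrast, $W$ tends to decrease. Summing over the cubes $Q$ that lie $g$ levels below a cube $P$ and meet $\Gamma$, we have
\begin{equation}\label{eq:decay}
\sum_Q2^{W(Q)}\ell(Q)\le C_0\,\zeta^g\,2^{W(P)}\ell(P).
\end{equation}
Indeed, $2^{W(Q)-W(P)}\le2^{-\theta g}\prod_{i=1}^g(1+w(Q^i))$, where $Q^i$ is the ancestor of $Q$ that lies $i$ levels below $P$. Expand the product and consider the term with indices $i\in S$. Use \eqref{eq:thin} at the levels in $S$, and the counting bound for graphs on the at most $|S|+1$ stretches of remaining levels. The sum of this term over $Q$ is then at most $C_0(C_0\eta)^{|S|}2^{gT}$. Summing over $S$ gives \eqref{eq:decay}.

The values of $W$ on adjacent cubes are unrelated, so we smooth it. For $r\ge0$ let
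\[
\omega(x,r)=\sum_{\ell(Q)\ge\min(r,1)}2^{W(Q)}\Big(1+\frac{\dist(x,Q)}{\ell(Q)}\Big)^{-n-2},\qquad u=\log\omega .
\]
Then $u\ge0$, $u$ is non-increasing in $r$, and $u\le C$ for $r\ge1$. It is slowly varying: each term changes by a bounded factor when $x$ moves by $\ell(Q)$, and the terms of one level are dominated by a constant times those of the level above.

We claim that for every graph $\Gamma$ and every ball,
\begin{equation}\label{eq:A1}
\int_{\Gamma\cap\overline B(x_0,\ell)}\omega(x,0)\,ds\le C\ell\,\omega(x_0,\ell).
\end{equation}
It suffices to treat $\ell=2^{-mT}$. Smaller intermediate radii then follow by slow variation, and radii $\ell>1$ by covering with unit balls. The terms with $\ell(Q)\ge\ell$ are harmless. Group the others by their ancestor $P$ of side $\ell$, and write $\dist(x_0,P)=D\ell$. If $D\ge2$, then on the ball the descendants of $P$ contribute at most
\[
C\sum_{g\ge1}2^{ngT}\,2^{W(P)+g}\,(D2^{gT})^{-n-2}\le C\,2^{W(P)}D^{-n-2}.
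\]
If $D<2$, we use
\[
\int_\Gamma\Big(1+\frac{\dist(x,Q)}{\ell(Q)}\Big)^{-n-2}ds\le C\ell(Q)\sum_z(1+|z|)^{-n-2},
\]
where the sum is over those $z\in\Z^n$ for which $Q$ meets $\Gamma-\ell(Q)z$. At each level apply \eqref{eq:decay} to these translates of $\Gamma$. The descendants of $P$ then contribute at most $C2^{W(P)}\ell$ to the integral. Summing over $P$ proves \eqref{eq:A1}.

Now let $\gamma:[0,\ell]\to\R^n$ be chord-arc, parametrized by length, with $\gamma(0)=x_0$. Put $c_0=1/(4\sqrt n)$. For some signed coordinate vector $e$, the function $G(t)=\gamma(t)\cdot e-c_0t$ satisfies $G(\ell)-G(0)\ge c_0\ell$. The set $R$ of times at which $G$ equals its running maximum therefore has measure at least $c_0\ell/2$. For $t<t'$ in $R$,
\[
|\gamma(t')-\gamma(t)|\le t'-t\le c_0^{-1}(\gamma(t')-\gamma(t))\cdot e ,
\]
so $\gamma(R)$ lies on a graph. By \eqref{eq:A1} and Chebyshev's inequality, there is a constant $\Lambda$ such that $u(x,0)\le u(x_0,\ell)+\Lambda$ on a subset of $\gamma$ of length at least $c_0\ell/4$.

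We finish with the John--Nirenberg argument. Let $C_1$ be the constant of slow variation of $u$. Bisect $\gamma$ repeatedly, and stop at the maximal subarcs $J$, with initial point $x_J$, for which
\[
u(x_J,|J|)>u(x_0,\ell)+\Lambda+C_1 .
\]
Since $u$ is monotone in $r$, these arcs miss the subset just found, so their total length is at most $(1-c_0/4)\ell$. The numbers $u(x_J,|J|)$, and the values of $u(\cdot,0)$ outside the stopped arcs, are at most $u(x_0,\ell)+\Lambda+2C_1$. Iterating on the stopped arcs, we find that
\[
u(x,0)-u(x_0,\ell)>j(\Lambda+2C_1)
\]
only on a set of length at most $(1-c_0/4)^j\ell$. Moreover, $u(x_0,\ell)-C_1\le u(x,\rho)\le u(x,0)$ on $\gamma$ when $\rho\le\ell$.

Consequently, for a small $c_\theta>0$, the function $N_\theta=c_\theta u$ satisfies \eqref{eq:bmo} and the two normalizations in the statement. By convexity, so does
\[
N=\sum_{i\ge1}2^{-i}N_{1/(i+1)} .
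\]
By Lemma \ref{lem:basic}, almost every $x\notin F_\nu$ satisfies \eqref{eq:5theta} for some $\theta=1/(i+1)$. Since $\omega(x,2^{-mT})\ge2^{W(Q_{mT}(x))}$ and all $N_\theta$ are non-negative, the growth of $N$ follows from \eqref{eq:growth}.
\end{proof}

It remains to turn $N$ into a mapping. The reduction from closed curves to chord-arc curves in the next proof is a variant of the surgery of \cite{HeSp}. A different method of prescribing derivatives, by quasiconformal flows, is found in \cite{BHS}.

\begin{proposition}\label{pr:map}
Let $N$ be as in Proposition \ref{pr:potential}. Let $\lambda$ be complex if $n=2$ and real otherwise, with $|\lambda|\le\lambda_0(n)$. Then there is a $(1+C|\lambda|)$-quasiconformal $f:\R^n\to\R^n$ such that, whenever $|y-x|=r>0$,
\begin{equation}\label{eq:map}
\big|e^{\lambda N(x,r)}(f(y)-f(x))-(y-x)\big|\le C|\lambda|\,r .
\end{equation}
Here $C$ depends only on $n$.
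\end{proposition}

\begin{proof}
We may assume $\lambda\ne0$. Fix $\rho>0$ and put $E(x)=e^{-\lambda N(x,\rho)}$. For a chord-arc curve $\gamma$ of length $\ell$ starting at $x_0$, put $E_\gamma=e^{-\lambda N(x_0,\max(\ell,\rho))}$. By \eqref{eq:bmo} if $\ell\ge\rho$, and by slow variation if $\ell<\rho$,
\begin{equation}\label{eq:osc}
\int_\gamma|E-E_\gamma|\,ds\le C_2|\lambda|\,|E_\gamma|\,\ell .
\end{equation}
After enlarging $C_2$, the same bound holds for the integral over the chord of $\gamma$. Assume $C_2|\lambda|\le1/8$ and put $\varepsilon=10C_2|\lambda|$. For a coordinate vector $e_i$ and a rectifiable curve $\gamma$, let
\[
\Phi(\gamma)=\int_\gamma(E\gamma')\cdot e_i\,ds+\varepsilon\int_\gamma|E|\,ds ,
\]
where $\gamma'$ is the unit tangent.

We claim that $\Phi\ge0$ on closed curves. Suppose that $\Phi(\gamma_0)<0$. Minimize $\Phi$ over the closed curves which lie in a fixed closed ball containing $\gamma_0$ and are no longer than $\gamma_0$. A minimizer exists, because under uniform convergence with bounded lengths the first integral is continuous and the second is lower semicontinuous. It is not constant. Call a subarc of it \emph{slack} if its length is positive and at least twice that of its chord. The whole curve is slack.

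Replacing a subarc by its chord gives an admissible competitor. Since $E$ is continuous and non-zero, this decreases $\Phi$ for every sufficiently short slack subarc. So the lengths of the slack subarcs are bounded away from zero, and there is a shortest one, $\gamma$, of length $\ell$. None of its proper subarcs is slack. Hence $\gamma$ is chord-arc and its chord has length $\ell/2$. By \eqref{eq:osc}, replacing $\gamma$ by the chord changes $\Phi$ by at most
\[
\Big(2C_2|\lambda|-\varepsilon\big(\tfrac12-2C_2|\lambda|\big)\Big)|E_\gamma|\,\ell<0 .
\]
This contradiction proves the claim.

Define the $i$th coordinate of $f(x)$ as the infimum of $\Phi$ over all curves from $0$ to $x$. By the claim it is finite, and $f(0)=0$. Appending the segment $[x,y]$, in either direction, gives
\[
\Big|f(y)-f(x)-\frac{y-x}{|y-x|}\int_{[x,y]}E\,ds\Big|\le\sqrt n\,\varepsilon\int_{[x,y]}|E|\,ds .
\]
Together with \eqref{eq:osc}, this is \eqref{eq:map} with $N(x,\max(r,\rho))$ in place of $N(x,r)$. Since $N(x,r)\le C+C\log(1/r)$ for $r\le1$, these mappings are locally H\"older continuous, uniformly in $\rho$. A limit along a sequence $\rho\to0$ satisfies \eqref{eq:map}.

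For small $|\lambda|$, inequality \eqref{eq:map} shows that $f$ is injective and orientation preserving, and that $|f(y)-f(x)|$ varies by a factor at most $1+C|\lambda|$ on each sphere about $x$. So $f$ is $(1+C|\lambda|)$-quasiconformal.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{th:main}]
(i) We may assume that $k>0$ and that $\phi$ fixes $0$ and $1$. Let $\mu$ be its Beltrami coefficient. For $\lambda\in\D$, let $\phi_\lambda$ be the normalized solution with coefficient $\lambda\mu/k$. It depends holomorphically on $\lambda$, with $\phi_0$ the identity and $\phi_k=\phi$. Put
\[
v=\partial_\lambda\phi_\lambda\big|_{\lambda=0},\qquad b(x,r)=\frac{v(x+r)-v(x)}r .
\]
By quasisymmetry, $(\phi_\lambda(y)-\phi_\lambda(y'))/(\phi_\lambda(x+r)-\phi_\lambda(x))$ is uniformly bounded for $|\lambda|\le1/2$ and $y,y'\in\overline B(x,2r)$. Cauchy's estimate at $\lambda=0$ gives
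\[
|v(y)-v(y')-b(x,r)(y-y')|\le Cr,\qquad y,y'\in\overline B(x,2r).
\]
Hence $b$ is slowly varying. Cutting a segment into pieces of length between $\rho/2$ and $\rho$, we also get
\[
\int_0^hb(x+te,\rho)\,dt=\frac{v(x+he)-v(x)}e+O(h)=h\,b(x,h)+O(h).
\]
So \eqref{eq:segment} holds with $\kappa=0$, and $b(x,r)=o(\log(1/r))$ for almost every $x\in F_\nu$.

Next, apply \eqref{eq:diff} to the pull-back of area under $\phi_\lambda$, for $\lambda$ in a countable dense subset of $\D$. By quasisymmetry, at almost every $x$ and for each such $\lambda$,
\begin{equation}\label{eq:area}
|\phi_\lambda(x+t)-\phi_\lambda(x)|^2=O\big(\nu(B(x,t))\big),\qquad t\to0 .
\end{equation}
Fix a fibred point $x$ with both properties and with $s=s(x)\le2$. By Lemma \ref{lem:basic}, $s\ge1$. The holomorphic functions
\[
\tau_t(\lambda)=\frac{\log(\phi_\lambda(x+t)-\phi_\lambda(x))}{\log t},\qquad\tau_t(0)=1,\quad0<t<\tfrac12,
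\]
depend continuously on $t$ and have locally uniformly bounded real parts, so they form a normal family. Every point of $\stex_\phi(x)$ is therefore of the form $\tau(k)$, where $\tau$ is a limit of $\tau_t$ along a sequence $t\to0$. Since $\tau_t'(0)=b(x,t)/\log t$, and by \eqref{eq:area},
\[
\tau(0)=1,\qquad\tau'(0)=0,\qquad\Re\tau\ge s/2 .
\]
If $s=2$, then $\tau\equiv1$. Otherwise $(\tau-1)/(\tau+1-s)$ maps $\D$ into $\overline\D$ and vanishes to second order at $0$, and the Schwarz lemma gives \eqref{eq:main}. The same argument with $1$ in place of $s$ gives $|\tau(k)-1|\le k^2|\tau(k)|$, which describes the disk \eqref{eq:hps}.

Suppose now that $\phi$ is $L$-bilipschitz. Its stretching exponents equal $1$, so only rotation has to be considered. Let $A(y,y')$ be a continuous branch of the argument of $(\phi(y)-\phi(y'))/(y-y')$ on $\{y\ne y'\}$; see \cite[Section 2.2]{AIPS}. Since $|\nabla A|\le C/|y-y'|$, the function $b(x,r)=A(x+r,x)$ is slowly varying. For a segment $J$, let $\Delta_J$ be the difference quotient of $\phi$ over $J$ and $A_J$ the corresponding value of $A$. Then $A_J=b(y,|J|)+O(1)$ for $y\in J$.

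Bisect a segment of length $h$ repeatedly. The $\Delta_J$ form a bounded martingale. Let $\varepsilon_J^2$ be the mean of $|\Delta_{J'}-\Delta_J|^2$ over the subsegments $J'$ that lie $q$ generations below $J$, so that
\[
\sum_J\varepsilon_J^2\,|J|\le qL^2h .
\]
The halves of $J$ have $\Delta_{J^\pm}=\Delta_J(1\pm\xi)$ with $|\xi|\le L\varepsilon_J$. If $q=q(L)$ is large and $\varepsilon_J$ is small, then $\phi$ is uniformly close to an affine map on $J$. In this case $A_{J^\pm}-A_J$ are the principal arguments of $1\pm\xi$, and their mean is $O(\varepsilon_J^2)$. If $\varepsilon_J$ is not small, the same bound holds because these differences are bounded. Summing over $J$ gives \eqref{eq:segment} with $\kappa=0$. By Proposition \ref{pr:average}, the rate of rotation vanishes almost everywhere on $F_\nu$.

(ii) Take $N$ from Proposition \ref{pr:potential} and a small absolute constant $c>0$. Put
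\[
\beta(x)=c\,\limsup_{r\to0}\frac{N(x,r)}{\log(1/r)},
\]
and let $f_\lambda$ be the mapping of Proposition \ref{pr:map} for the parameter $c\lambda$. For small $c$ it has $k\le|\lambda|$. By \eqref{eq:map},
\[
\log(f_\lambda(x+t)-f_\lambda(x))=\log t-c\lambda N(x,t)+O(c).
\]
This determination of the logarithm is continuous in $t$, since a jump would be both $O(c)$ and a multiple of $2\pi i$. Hence $1+\lambda\beta(x)\in\stex_{f_\lambda}(x)$. For imaginary $\lambda$ the exponential in \eqref{eq:map} has modulus one, so $f_\lambda$ is $(1+|\lambda|)$-bilipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:space}]
Part (ii) follows from Propositions \ref{pr:potential} and \ref{pr:map} exactly as in the plane. In (i) we may assume that $\varepsilon=K-1$ is small, since the exponents always lie in $[1/K,K]$.

We first check that on each ball $B$ there is a similarity $S$ with
\begin{equation}\label{eq:sim}
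|f-S|\le C\varepsilon\,\diam S(B)\qquad\text{on }B .
\end{equation}
It suffices to consider $B=B(0,1)$. Let $M_j$ be given by \eqref{eq:resh} for $B(0,2^j)$, and put $p_j=M_j^{-1}(\infty)$. The image of this ball under $M_j^{-1}\circ f$ contains $B(0,2^{j-1})$. Thus $|p_j|\ge2^{j-1}$, and the M\"obius map $M_{j+1}^{-1}\circ M_j$ moves the points of $B(0,2^{j-1})$ by at most $C\varepsilon2^j$. After rescaling by $2^{-j}$ it is therefore $C\varepsilon$-close to the identity in the spherical metric. Since it takes $p_j$ to $p_{j+1}$,
\[
|p_j|^{-1}\le|p_{j+1}|^{-1}+C\varepsilon2^{-j}.
\]
Summing gives $|p_0|^{-1}\le C\varepsilon$, and \eqref{eq:sim} holds with $S$ the linearization of $M_0$ at $0$.

By quasisymmetry, $b(x,r)=\log(|f(x+re_1)-f(x)|/r)$ is slowly varying. Let $\Delta_J\in\R^n$ be the increment of $f$ over a segment $J$, divided by $|J|$. Then $\log|\Delta_J|=b(y,|J|)+O(1)$ for $y\in J$. By \eqref{eq:sim}, the halves of $J$ have $\Delta_{J^\pm}=\Delta_J\pm\xi$ with $|\xi|\le C\varepsilon|\Delta_J|$. Hence
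\[
\tfrac12\big(\log|\Delta_{J^+}|+\log|\Delta_{J^-}|\big)=\log|\Delta_J|+O(\varepsilon^2).
\]
Repeated bisection gives \eqref{eq:segment} with $\kappa=C\varepsilon^2$, and Proposition \ref{pr:average} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:equiv}]
By Theorem \ref{th:main}(i), condition (a) implies (b) and (d). Clearly (b) implies (c). Condition (c) applied to $f_{1/j}$ with $j\to\infty$, or condition (d) applied to $f_{i/2}$, forces $\beta=0$ almost everywhere. This gives (a).
\end{proof}

\section{Further comments and discussion}\label{se:comments}

We first give examples of fibred measures. Let $V$ be a vector measure whose divergence is a measure, and let $\nu=|V|$. At almost every $x$, the direction $e$ of $V$ has a Lebesgue point and $|\operatorname{div}V|$ satisfies \eqref{eq:diff}. Integrating by parts in \eqref{eq:a} with $e=e(x)$ shows that $a(B(x,r))\to0$. By differentiation, the same holds for all measures absolutely continuous with respect to $\nu$. This covers length on rectifiable sets, and the product of an arbitrary measure on $\R^{n-1}$ with length on $\R$. Rectifiable curves are not necessary, however. If all blow-ups of a quasiconformal mapping $g$ at points of a line are similarities, then the image under $g$ of length on that line is fibred at every point of its support, whether or not the image curve is rectifiable.

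In the other direction, suppose that $\nu(F_\nu)>0$. By the proof of Lemma \ref{lem:basic}, at almost every fibred point there are radii $r\to0$ along which $a(B(x,r))\to0$ and $\nu(B(x,r))\le\Lambda\nu(B(x,r/2))$. The rescaled measures then have a non-zero weak limit in the unit ball whose support is a union of parallel chords. So if no blow-up of a closed set contains a segment, every measure on the set has $\nu(F_\nu)=0$. The von Koch curve and the four-corner Cantor set are examples. The same conclusion holds for Hausdorff measure on an Ahlfors $s$-regular quasiarc with $s>1$. Indeed, the limit would need infinitely many disjoint chords of length bounded below, and a blow-up of a quasiarc cannot contain them. For the curves suggested in \cite{HPS}, then, rectifiability gives exactly the bound of the line, while on a snowflake the order is linear, however close to $1$ its dimension may be.

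Theorem \ref{th:main} also bounds the dimension of images. Let $A\subset F_\nu$ be a planar Borel set of positive measure on which $s(x)\ge s$. By \eqref{eq:main}, the stretching exponents of $\phi$ are almost everywhere on $A$ at most $(1+k^2-k^2s)/(1-k^2)$. Quasisymmetry and the mass distribution principle give
\[
\dim\phi(A)\ge\frac{(1-k^2)\,s}{1+k^2-k^2s},
\]
which is the bound of \cite{Astala} with $k^2$ in place of $k$.

We have not determined the best constant in \eqref{eq:main}. The order $k^2$ is the right one for the line, as the examples of \cite{AIPP} indicate, but by \cite{Ivrii} one should not expect the coefficient to be optimal; compare \cite[Section 4]{HPS}. We also do not know whether the order $k^2$ is attained for every fibred planar measure of dimension less than $2$. A positive answer would mean that the optimal distortion is always of order exactly $k$, $k^2$ or $0$.

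\end{document}
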